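\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zb}{\overline{\mathbb{Z}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\y}{\mathfrak{y}}
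\newcommand{\rb}{\overline\rho}
\numberwithin{equation}{section}

\begin{document}

\title[Lifting Galois representations over finite rings]{Lifting Galois representations over finite rings to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80}

\begin{abstract}
Let $F$ be a number field, let $\ell$ be a prime with $\zeta_\ell\notin F$, and let $A$ be a finite local ring of residue characteristic $\ell$. We show that every continuous representation $G_F\longrightarrow GL_N(A)$ lifts to a representation, unramified outside finitely many primes, over a reduced finite flat $\Z_\ell$-algebra. Nothing is assumed about the residual representation. It follows that the universal lifting ring of any mod $\ell$ representation of $G_F$ is reduced and flat over $\Z_\ell$. We also obtain geometric lifts of odd representations, and deduce for $\ell\geq5$ that every odd representation $G_\Q\longrightarrow GL_2(A)$ is modular.
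\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field, let $k$ be a finite field of characteristic $\ell$, and let $\rb:G_F\longrightarrow GL_N(k)$ be a continuous representation. The lifts of $\rb$ unramified outside a finite set $S$ are parametrised by a complete Noetherian local ring $R_S$ (Mazur, \cite{mazur}). Lifts with arbitrary ramification are parametrised by $R=\varprojlim_S R_S$. Ramakrishna \cite{ramakrishna} for $N=2$, and Manoharmayum \cite{man} for $N\geq3$, showed that some $R_S$ has a point of characteristic zero when $\rb$ has big image and satisfies a few further conditions. One such point says little about $R$, which could still have $\ell$-torsion, nilpotents, or whole components in characteristic $\ell$. One would like to know whether representations in characteristic zero account for \emph{every} deformation of $\rb$. In this article we show that they do, for all $\rb$, provided $F$ does not contain a primitive $\ell$-th root of unity $\zeta_\ell$.

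To state the result, write $W=W(k)$ for the Witt ring. By an \emph{order} we mean a reduced local $W$-algebra with residue field $k$ which is finite and free over $W$. A representation over an order is thus a finite collection of $\ell$-adic representations tied together by congruences. We call a representation \emph{finitely ramified} if it is unramified outside finitely many primes.

\begin{mainthm}
Let $N\geq2$, and assume that $\zeta_\ell\notin F$. Let $A$ be a finite local ring with residue field $k$, and let $\rho_A:G_F\longrightarrow GL_N(A)$ be a continuous representation. Then there are an order $B$, a surjection $B\longrightarrow A$, and a continuous lift $\rho:G_F\longrightarrow GL_N(B)$ of $\rho_A$ such that:
\begin{itemize}
\item $\rho$ is finitely ramified; and,
\item the image of $\rho$ contains an open subgroup of $SL_N(B)$.
\end{itemize}
If $\chi:G_F\longrightarrow W^\times$ is a finitely ramified character lifting $\det\rho_A$, we can take $\det\rho=\chi$.

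In particular, for every $\rb:G_F\longrightarrow GL_N(k)$, no non-zero element of $R$ vanishes at all the finitely ramified lifts of $\rb$ to $\Zb$. Hence $R$ is reduced and flat over $\Z_\ell$.
\end{mainthm}

Over $\Q$ this covers every odd $\ell$. The proof gives a local-global principle for a class of reductive groups which includes the exceptional ones (Theorem \ref{general}), and it gives geometric lifts of odd representations (Theorem \ref{geometric}). When $N=2$, $F=\Q$ and $\ell\geq5$ we obtain a form of Serre's conjecture over finite rings: every odd $\rho_A$, residually reducible or not, comes from a homomorphism of an $\ell$-adic Hecke algebra to $A$. See Theorem \ref{modular}.

The case $A=k$ has a long history. Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2} lifted irreducible, and many reducible, representations for large $\ell$. Recently Luo \cite{luo} showed that every $\rb:G_F\longrightarrow GL_N(k)$ has a finitely ramified lift to characteristic zero, with no condition on $F$ or $\ell$. Even for $A=k$ one cannot always take $B=W$ (Scavia, \cite{scavia}), and one cannot always avoid new ramification (see \cite[Remark 1.2]{luo}). Nikoloski and Patrikis \cite{NP} extended the results of \cite{FKP1,FKP2} to quotients of discrete valuation rings. Statements about the whole deformation ring are of a different kind. For local fields, flatness and reducedness are theorems of B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP1} and of Shotton \cite{shotton}. Our theorem is a global counterpart of these results, and uses them. The density theorems for odd two-dimensional representations in \cite{GM,boeckle,deo} hold for a fixed $S$, but they rest on modular forms and on hypotheses about $\rb$.

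There are two new ingredients in our argument. The first is a change of coefficients. Starting from an order $B_0\longrightarrow A$ over which $\rho_A$ lifts locally, we construct a larger order $B\longrightarrow A$ and an element $t$ in its kernel such that $B/t^n$ is an \emph{$A$-algebra}, with $n$ as large as we please. The first $n$ steps of the lifting problem then become split. The second is a cohomological estimate: once the image contains the congruence subgroup of level $t$, the obstructions that auxiliary primes cannot remove are killed by a power of $t$ \emph{which does not depend on $B$}. The ring $B$ is in general very singular and depends on $n$, so this uniformity is essential. It is the only place where $\zeta_\ell\notin F$ is needed, beyond making $\ell$ odd.

The remaining techniques are adapted from earlier work. The pairing of auxiliary primes in section \ref{doubling section} is the doubling method of Khare, Larsen and Ramakrishna \cite{KLR}, and our local conditions at these primes are those of \cite{ramakrishna,HR,FKP1}. The split problem is solved by a form of Shafarevich's shrinking procedure \cite[IX.6]{NSW}. Luo \cite{luo} uses such a procedure over a highly ramified discrete valuation ring, and then lifts by letting the last few digits change; we follow the same plan. The passage to finite ramification is the relative Selmer group argument of \cite{FKP1}, in a form close to that of \cite{luo}.

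We prove nothing when $\zeta_\ell\in F$, and so nothing for $\ell=2$. Nor do we prove that an individual $R_S$ is flat when $\rb$ is absolutely irreducible.

\begin{notation}
Rings are commutative and representations are continuous. The prime $\ell$ is odd, and $\omega$ is the $\ell$-adic cyclotomic character. A \emph{point} of a $W$-algebra is a $W$-homomorphism to the ring of integers of a finite extension of $W[1/\ell]$ in $\overline\Q_\ell$. Composing a representation with a point gives a \emph{specialisation}. The letters $S$ and $\Sigma$ denote finite sets of primes of $F$ containing those above $\ell$ and $\infty$. We write $F_S$ for the maximal extension unramified outside $S$, $G_{F,S}$ for its Galois group, and $G_v$ for a decomposition group at $v$. At a finite prime $w\nmid\ell$ of norm $q_w$, we write $\sigma_w$ for a lift of arithmetic Frobenius and $\tau_w$ for a generator of tame inertia. When a prime is produced by the Chebotarev density theorem, $G_w$ is chosen so that $\sigma_w$ is the prescribed element.
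\end{notation}

\section{Preliminaries}

In this section we construct the coefficient rings that we need, fix the groups in which our representations take values, and recall the obstruction theory.

\subsection{Orders}

\begin{lemma}\label{compact}
Let $C$ be a complete Noetherian local $W$-algebra with residue field $k$, and let $C\longrightarrow A$ be a local homomorphism to a finite local ring. Suppose that $X$ is a set of points of $C$ and that $\bigcap_{x\in X}\ker x$ maps to zero in $A$. Then $C\longrightarrow A$ factors through the order $C/\bigcap_{x\in X'}\ker x$ for some finite $X'\subseteq X$.
\end{lemma}

\begin{proof}
The complement of $\ker(C\to A)$ is compact, and is covered by the open sets $C\setminus\ker x$.
\end{proof}

\begin{lemma}\label{blowup}
Let $B_0\longrightarrow A$ be a surjection from an order to a finite local ring, with kernel $J$, and let $n\geq1$. There are an order $B\supseteq B_0$, an extension $B\longrightarrow A$ of the given map, and a non-zero-divisor $t\in\ker(B\to A)$ such that $J\subseteq t^nB$.
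\end{lemma}

\begin{proof}
Choose $c$ with $\ell^c\in J$, and then $s\geq2$ with $J^s\subseteq\ell^cJ$. Set
\[
B:=B_0[t,\,Jt^{-n}]\subseteq B_0[1/\ell][t]/(t^{ns}-\ell^c).
\]
The ring on the right is reduced, and $t$ is a unit in it. Each generator of $B$ over $B_0$ has a power lying in $J$. Hence $B$ is an order.

Let $\mathfrak a$ be the ideal of $B$ generated by $J$, $t$ and $Jt^{-n}$. It suffices to show that $\mathfrak a\cap B_0=J$. Grade $B$ by the exponent of $t$ modulo $ns$. The part of $\mathfrak a$ in degree zero is the sum of $J$ and the modules $J^jt^{i-nj}=J^j\ell^{ce}$, where $i,j\geq0$ are not both zero and $i-nj=nse$. If $e>0$ this module lies in $\ell^cB_0\subseteq J$. If $e=0$ then $j>0$. If $e<0$ then $j\geq s|e|$, and the module lies in $J^{|e|}$. So it lies in $J$ in every case.
\end{proof}

\subsection{Reductive groups}\label{groups}
Let $G$ be a split connected reductive group over $W$, with split maximal torus $T$, roots $\Phi$, root subgroups $u_\alpha$ and root vectors $X_\alpha$. Let $G'$ be the derived group, let $\g$ be its Lie algebra, and put $T'=T\cap G'$. \emph{We assume that $\Phi$ is irreducible and that $\ell$ does not divide the order of the fundamental group of $G'$.} The \emph{multiplier} of a representation is its composite with $\nu:G\longrightarrow G/G'$. For the main theorem one only needs $G=GL_N$, where $\nu=\det$.

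For a proper ideal $I$ of a finite local ring or an order $C$, we write $G'(I)$ for the kernel of $G'(C)\longrightarrow G'(C/I)$. It is generated by $T'(I)$ and the groups $u_\alpha(I)$. If $I^2=0$ then $G'(I)\cong\g\otimes I$, and we write its elements as $1+X$. Since $\ell$ is odd, $\alpha(T'(I))=1+I$ for each root $\alpha$. We use two further facts.
\begin{enumerate}
\item[(G1)] $\g$ is spanned by the elements $\Ad(g)X_\alpha$ with $g\in G(W)$ and $\alpha\in\Phi$.
\item[(G2)] A closed subgroup of $G'(I)$ which maps onto $G'(I)/G'(I^2)$ is all of $G'(I)$.
\end{enumerate}
Indeed, the elements $H_\alpha=[X_\alpha,X_{-\alpha}]$ span the Lie algebra of $T'$, and $\Ad(u_{-\alpha}(1))X_\alpha=X_\alpha-H_\alpha-X_{-\alpha}$. This gives (G1). As $[H_\alpha,X_\alpha]=2X_\alpha$ we have $[\g,\g]=\g$, and (G2) follows by taking successive commutators.

\subsection{Global obstructions}\label{obstructions}
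Let $M$ be a finite $G_{F,\Sigma}$-module of $\ell$-power order and let $M^*$ be its Cartier dual. We write $x\cdot y$ for the pairing of $M$ with $M^*$, and $\langle\ ,\ \rangle_v$ for the local Tate pairing. We use Poitou--Tate duality as in \cite[Chapter VIII]{NSW}. In particular $\Sha^2(F,M)$ is finite and dual to $\Sha^1(F,M^*)$. If $K/F$ is finite Galois and $G_K$ acts trivially on $M^*$, then $\Sha^1(F,M^*)\subseteq H^1(K/F,M^*)$.

Let $C$ be a finite local ring and let $I$ be an ideal of square zero. Fix a multiplier $G_{F,\Sigma}\longrightarrow(G/G')(C)$, which all lifts are required to have. Let $\rho:G_{F,\Sigma}\longrightarrow G(C/I)$ have this multiplier, put $M=\g\otimes I$, and suppose we are given lifts $x_v:G_v\longrightarrow G(C)$ for $v\in\Sigma$. There are two obstruction classes.
\begin{enumerate}
\item[(O1)] The obstruction to lifting $\rho$ as a representation of $G_F$. It lies in $\Sha^2(F,M)$.
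\item[(O2)] The obstruction to lifting $\rho$ as a representation of $G_{F,\Sigma}$ whose restriction to each $G_v$, $v\in\Sigma$, is $M$-conjugate to $x_v$. It lies in $H^2_c(G_{F,\Sigma},M)$, which is the dual of $H^1(G_{F,\Sigma},M^*)$. With suitable signs, replacing $x_v$ by $(1+z_v)x_v$ adds $\sum_v\langle z_v,\ \rangle_v$ to it.
\end{enumerate}
Both classes are functorial in $(C,I)$. This has the following consequence. Let $t$ be a non-zero-divisor in the maximal ideal of an order $B$. For $n\geq m$, the problem of lifting from $B/t^n$ to $B/t^{n+m}$ has $M=\g\otimes B/t^m$. If $o_n$ is either obstruction class, and $o_j$ is the class obtained by reducing the data to $B/t^{j+m}\longrightarrow B/t^j$, then
\begin{equation}\label{shift}
o_j=t^{n-j}o_n\qquad(m\leq j\leq n).
\end{equation}

Finally, subgroups $L_v\subseteq H^1(G_v,M)$ for $v\in\Sigma$ define a Selmer group $\Sel\subseteq H^1(G_{F,\Sigma},M)$, and their annihilators define a dual Selmer group $\Sel^*\subseteq H^1(G_{F,\Sigma},M^*)$. The formula of Greenberg and Wiles reads
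\begin{equation}\label{wiles}
\frac{|\Sel|}{|\Sel^*|}=\frac{|H^0(F,M)|}{|H^0(F,M^*)|}\prod_{v\in\Sigma}\frac{|L_v|}{|H^0(G_v,M)|}.
\end{equation}

\section{Galois cohomology}

\subsection{Classes with prescribed local behaviour}\label{doubling section}
In this subsection $M$ is a finite $G_{F,\Sigma}$-module killed by $\ell^f$, and $K\subseteq F_\Sigma$ is a finite Galois extension of $F$ such that $G_K$ acts trivially on $M$ and on $\mu_{\ell^f}$.

Suppose that $w\notin\Sigma$ and that $G_w$ acts trivially on $M$ and $\mu_{\ell^f}$. A local class is then determined by its values on $\sigma_w$ and $\tau_w$, and these are arbitrary. The cup product on $H^1(G_w,\Z/\ell^f)$ is perfect and alternating. So, once a generator of $\mu_{\ell^f}$ is fixed, we can choose $\tau_w$ in such a way that
\begin{equation}\label{pairing}
\langle x,\eta\rangle_w=x(\tau_w)\cdot\eta(\sigma_w)-x(\sigma_w)\cdot\eta(\tau_w).
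\end{equation}

\begin{proposition}\label{doubling}
Let $X_1,\ldots,X_r$ generate the group $M$, and let $\gamma_1,\ldots,\gamma_r\in\Gal(K/F)$ act trivially on $M$ and $\mu_{\ell^f}$. Let $z_v\in H^1(G_v,M)$, $v\in\Sigma$, be classes such that:
\begin{enumerate}
\item[(i)] $\sum_{v\in\Sigma}\langle z_v,\eta\rangle_v=0$ for all $\eta\in H^1(K/F,M^*)$;
\item[(ii)] $\sum_{v\in\Sigma}\langle z_v,\theta z_v\rangle_v=0$ for all $\theta\in\Hom_{G_F}(M,M^*)$.
\end{enumerate}
Then there are a finite set $Q$ of primes outside $\Sigma$ and a class $h\in H^1(G_{F,\Sigma\cup Q},M)$ restricting to $z_v$ at each $v\in\Sigma$, with the following property. For each $w\in Q$ there is an index $i$ with
\[
\sigma_w|_K=\gamma_i,\qquad h(\sigma_w)=0,\qquad h(\tau_w)=\pm X_i,
\]
and every index occurs.
\end{proposition}

\begin{proof}
Replace each pair $(\gamma_i,X_i)$ by the two pairs $(\gamma_i,\pm2X_i)$, and renumber. We now want $h(\tau_w)=X_i/2$, and we have
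\begin{equation}\label{cancel}
\sum_iX_i\cdot\eta(\gamma_i)=0\qquad\text{for all }\eta\in H^1(K/F,M^*).
\end{equation}

We shall construct disjoint sets $Q_n=\{w_{n,i}\}_i$ of primes outside $\Sigma$ and classes $h_n\in H^1(G_{F,\Sigma\cup Q_n},M)$ for all $n\geq1$. Write $\sigma_{n,i},\tau_{n,i}$ for the generators at $w_{n,i}$, and put $d_{n,i}:=h_n(\sigma_{n,i})$. We require that:
\begin{itemize}
\item $h_n$ restricts to $z_v$ at each $v\in\Sigma$;
\item $\sigma_{n,i}|_K=\gamma_i$ and $h_n(\tau_{n,i})=X_i$;
\item $h_n(\sigma_{m,i})=h_m(\sigma_{n,i})=-d_{m,i}$ whenever $m<n$.
\end{itemize}
Since $M$ is finite there will be $m<n$ with $d_{m,i}=d_{n,i}$ for all $i$. Then $h=(h_m+h_n)/2$ and $Q=Q_m\cup Q_n$ have the required properties.

Suppose that the $h_m$ with $m<n$ have been found, and let $K'$ be the field they cut out over $K$. Looking at inertia groups, we see that $(h_m)_{m<n}$ maps $\Gal(K'/K)$ isomorphically onto $M^{n-1}$. So there are $g_i\in G_F$ above $\gamma_i$ with $h_m(g_i)=-d_{m,i}$ for all $m<n$. Put $\Sigma'=\Sigma\cup\bigcup_{m<n}Q_m$. For $v=w_{m,i}$ let $z_v$ be the unramified class with value $-d_{m,i}$ on Frobenius. Consider the functional
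\[
\Lambda(\eta):=\sum_{v\in\Sigma'}\langle z_v,\eta\rangle_v+\sum_iX_i\cdot\eta(g_i),\qquad\eta\in H^1(G_{F,\Sigma'},M^*).
\]

We claim that $\Lambda$ vanishes on $H^1(K'/F,M^*)$. By inflation and restriction, this group is generated by $H^1(K/F,M^*)$ and the classes $\theta h_m$ with $\theta\in\Hom_{G_F}(M,M^*)$. On the former, $\Lambda$ vanishes by (i) and \eqref{cancel}. For the latter, \eqref{pairing} gives
\[
\Lambda(\theta h_m)=\sum_{v\in\Sigma}\langle z_v,\theta z_v\rangle_v-\sum_i\bigl(X_i\cdot\theta d_{m,i}-d_{m,i}\cdot\theta X_i\bigr).
\]
The two sums on the right add up to $\sum_v\langle h_m,\theta h_m\rangle_v$, which is zero by global reciprocity. The first is zero by (ii), and so both vanish. This proves the claim.

Replacing each $g_i$ by $x_ig_i$ with $x_i\in G_{K'}$ adds $\sum_iX_i\cdot\eta(x_i)$ to $\Lambda(\eta)$. These additional functionals form a group. Since the $X_i$ generate $M$, their common kernel is $H^1(K'/F,M^*)$. We can therefore choose the $g_i$ so that $\Lambda=0$. Now choose distinct primes $w_{n,i}\notin\Sigma'$ such that $\sigma_{n,i}$ agrees with $g_i$ on the extension of $K'$ cut out by the finite group $H^1(G_{F,\Sigma'},M^*)$. By Poitou--Tate duality, $\Lambda=0$ is exactly the condition for there to be a class $h_n$, unramified outside $\Sigma'\cup Q_n$, which restricts to $z_v$ on $\Sigma'$ and has $h_n(\tau_{n,i})=X_i$. This completes the induction.
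\end{proof}

\subsection{A uniform annihilation result}
We now show that conditions (i) and (ii) can be met at a bounded cost. We shall assume the following about the residual representation $\rb$.
\begin{enumerate}
\item[(R)] There is an element $\gamma_*\in G_F$, of profinite order prime to $\ell$, such that $\omega(\gamma_*)\not\equiv1\pmod\ell$ and $\rb(\gamma_*)$ is conjugate in $G(k)$ to an element of $T(k)$.
\end{enumerate}
If $\zeta_\ell\notin F$ then (R) holds for any $\rb$ after a finite extension of $k$, because an element of $G(k)$ of order prime to $\ell$ is semisimple.

\begin{theorem}\label{annihilation}
There is an integer $\kappa\geq1$, depending only on $G$ and $\ell$, with the following property. Let $B$ be an order, let $t\in\m_B$ be a non-zero-divisor, and let $\rho:G_F\longrightarrow G(B/t^n)$ be a representation whose reduction satisfies \textup{(R)}. Put $M=\g\otimes B/t^m$ with $m\leq n$, and suppose that $\ell^fM=0$. Let $F'/F$ be a finite Galois extension containing $\mu_{\ell^f}$ such that $\rho(G_{F'})\supseteq G'(tB/t^nB)$, and let $K$ be the extension of $F'$ cut out by $\rho$. Then:
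\begin{enumerate}
\item[(a)] $t^\kappa H^1(K/F,M^*)=0$;
\item[(b)] $t^\kappa\theta(t^\kappa M)=0$ for every additive $G_F$-equivariant map $\theta:M\longrightarrow M^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
View $\Gamma=\Gal(K/F)$ as a subgroup of $G(B/t^n)\times\Gal(F'/F)$. It contains the image of $G'(tB)\times1$. Since $\rho(\gamma_*)$ has order prime to $\ell$, we may conjugate $\rho$ so that $\rho(\gamma_*)$ is the image of some $s\in T(W)$. Put $\zeta=\omega(\gamma_*)$, so that $\zeta-1$ is a unit. The $B$-module $Y=M^*$ is the direct sum of weight spaces $Y_\beta$ with $\beta\in\Phi\cup\{0\}$. On $Y_\beta$, an element $h\in T'(tB)$ acts by $\beta(h)$ and $\gamma_*$ acts by $\zeta\beta(s)$.

\medskip\noindent
{\it Claim:} There is a constant $c$, depending only on $G$ and $\ell$, with the following property. Let $\alpha\in\Phi$, let $V$ be a $B$-module, and let $\phi:V\longrightarrow Y_\beta$ be an additive map with
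\[
\phi(\alpha(h)x)=\beta(h)\phi(x)\quad(h\in T'(tB)),\qquad\phi(\alpha(s)x)=\zeta\beta(s)\phi(x).
\]
Then $t^c\phi(tV)=0$.

\medskip\noindent
{\it Proof of claim:} Recall that $\alpha(h)$ runs through $1+tB$. If $\beta=0$ we get $\phi(tx)=0$ at once. If $\beta=\alpha$ we get $\phi(bx)=b\phi(x)$ for all $b\in tB$. Hence $\phi(\alpha(s)tx)$ equals both $\alpha(s)\phi(tx)$ and $\zeta\alpha(s)\phi(tx)$, and so $\phi(tx)=0$. If $\beta=-\alpha$ then $\phi((1\pm t)x)=(1\pm t)^{-1}\phi(x)$, and adding these two equations gives $t^2\phi(x)=0$.

In the remaining cases there is a cocharacter $\lambda$ of $T'$ with $\langle\alpha,\lambda\rangle=0$ and $j:=\langle\beta,\lambda\rangle>0$. Then $\phi$ is killed by both elements $(1\pm t)^j-1$. A prime ideal of the power series ring $\Z_\ell[[t]]$ containing these two elements contains $t$. This is clear if it contains $\ell$, and otherwise it follows because two roots of unity with sum $2$ in characteristic zero are both $1$. So the ideal they generate contains a power of $t$ depending only on $j$ and $\ell$. The claim follows.

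\medskip
Now let $\eta$ be a cocycle on $\Gamma$ with values in $Y$. Let $H$ be the abelian subgroup of $\Gamma$ generated by $\gamma_*$ and $T'(tB)$. The group $H^1(H,Y_\beta)$ is killed by $h-1$ for every $h\in H$. It is therefore zero for $\beta=0$, and killed by $t$ for $\beta\neq0$. After multiplying $\eta$ by $t$ and subtracting a coboundary, we may assume that $\eta$ vanishes on $H$. Then $\eta(hgh^{-1})=h\eta(g)$ for all $h\in H$.

Fix a root $\alpha$ and put $p(b)=\eta(u_\alpha(b))$ for $b\in tB$. Let $Y^i$ be the sum of the $Y_\beta$ with $\langle\beta,\alpha^\vee\rangle\geq i$. Then $Y^{-3}=Y$ and $Y^4=0$, and $u_\alpha(b)$ acts trivially on $Y^i/Y^{i+1}$. Suppose that $t^ap(t^eB)\subseteq Y^i$. The components of $t^ap$ in $Y^i/Y^{i+1}$ are then additive on $t^eB$, and they satisfy the hypotheses of the claim. So $t^{a+c}p(t^{e+1}B)\subseteq Y^{i+1}$. After seven steps we have $t^{7c}p(t^8B)=0$.

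Thus $t^{7c}\eta$ vanishes on the normal subgroup $G'(t^8B)$, and so takes values in its invariants. An invariant element of $Y$ kills $(\alpha(h)-1)BX_\alpha$ for $h\in T'(t^8B)$, together with all conjugates of this module. By (G1) it kills $t^8M$. This proves (a) with $\kappa=7c+9$.

For (b), the claim applies to the components of $\theta$ on each root space $M_\alpha$. So the kernel of $t^c\theta$ contains every $tM_\alpha$. This kernel is stable under $G'(tB)$. Applying $u_{-\alpha}(t)$ to $tbX_\alpha$, we see that it also contains $t^2bH_\alpha$. Hence $t^c\theta(t^2M)=0$.
\end{proof}

\subsection{Polynomial maps}
Theorem \ref{annihilation} only applies once the image is large. Before that point we shall meet (i) and (ii) by specialising variables, using the following elementary lemma (compare \cite{AM}).

A function $p$ from $\{0,1\}^m$ to an abelian group can be written uniquely as $p(a)=\sum_Ia^Ic_I$, where $I$ runs over the subsets of $\{1,\ldots,m\}$ and $a^I=\prod_{i\in I}a_i$. It has \emph{degree at most $d$} if $c_I=0$ whenever $|I|>d$.

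\begin{lemma}\label{polynomial}
Let $V,V'$ be finite abelian $\ell$-groups, and let $p:\{0,1\}^m\longrightarrow V$ have degree at most $d$.
\begin{enumerate}
\item[(a)] For any map of sets $\Psi:V\longrightarrow V'$, the degree of $\Psi\circ p$ is bounded in terms of $V$, $V'$ and $d$.
\item[(b)] If $p(0)=0$ and $m$ is large in terms of $V$ and $d$, then $p(a)=0$ for some $a\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell^f$ kill $V$ and $V'$. The map $\Psi$ extends linearly to the group ring $(\Z/\ell^f)[V]$, in which
\[
[p(a)]=\prod_{|I|\leq d}\bigl(1+a^I([c_I]-1)\bigr).
\]
The augmentation ideal is nilpotent, and (a) follows.

For (b), choose $s$ such that $\ell^f$ divides $\binom{\ell^s}{j}$ for $1\leq j\leq d$. If $m$ is large, Ramsey's theorem gives a set of $\ell^s$ indices on whose subsets $c_I$ depends only on $|I|$. Take $a$ to be its characteristic function.
\end{proof}

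\section{Local deformation conditions}

Throughout this section $\cO$ is the ring of integers of a finite extension $E$ of $W[1/\ell]$, with uniformiser $\varpi$. Smooth local deformation conditions through a given representation over a finite ring need not exist, and we only ask for smoothness in characteristic zero.

\subsection{Charts}
By a \emph{local condition} at $v$ we mean a set $\cC_v$ of representations $G_v\longrightarrow G(\Zb)$ which is stable under conjugation by $G(\Zb)$ and under $\Gal(\overline\Q_\ell/W[1/\ell])$.

\begin{definition}\label{chart}
A \emph{chart of dimension $d$} at $x:G_v\longrightarrow G(\cO)$ is a representation $x_y:G_v\longrightarrow G(\cO[[y_1,\ldots,y_d]])$, with $x_0=x$ and constant multiplier, such that the cocycles
\[
c_i=\frac{\partial x_y}{\partial y_i}\,x_y^{-1}\Big|_{y=0}\in Z^1(G_v,\g\otimes\cO)
\]
are linearly independent and their $E$-span contains all coboundaries. The \emph{members} of the chart are its specialisations at $y\in\varpi\cO^d$. Its \emph{tangent lattice} $Z$ is the set of cocycles in $\sum Ec_i$ with values in $\g\otimes\cO$. Its \emph{depth} is the least $a\geq0$ with $\varpi^aZ\subseteq\sum\cO c_i$.

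We say that $x$ is a \emph{smooth point of $\cC_v$ of dimension $d$} if, over some finite extension of $\cO$, it has a chart of dimension $d$ all of whose specialisations lie in $\cC_v$.
\end{definition}

\begin{example}\label{examples}
(a) Let $C$ be a reduced quotient of the universal lifting ring over $\cO$ with fixed multiplier, whose set of points is stable under conjugation by elements close to $1$. At a smooth $E$-point of $C[1/\ell]$ of dimension $d$, the implicit function theorem parametrises the nearby points by convergent power series in $d$ variables. Rescaling the variables gives a chart of dimension $d$ which factors through $C$.

(b) Let $v$ be infinite. As $\ell$ is odd, representations of $G_v$ lift without obstruction, and conjugation gives a chart of dimension $\dim\g-\dim\g^{G_v}$ at every point.
\end{example}

\begin{lemma}\label{moving}
Take a chart of depth at most $a$ with tangent lattice $Z$, and let $m\geq1$. Let $U$ be the set of members $x_y$ with $y\in\varpi^{a+m}\cO^d$. If $x'\in U$, $c\in Z$ and $j\geq2a+m$, then some member of $U$ is congruent to $(1+\varpi^jc)x'$ modulo $\varpi^{j+m}$.
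\end{lemma}

\begin{proof}
Write $x'=x_y$ and $\varpi^jc=\sum\delta_ic_i$, so that $\delta_i\in\varpi^{j-a}\cO$. The logarithmic derivatives of the chart at $y$ are congruent to the $c_i$ modulo $\varpi^{a+m}$, and $2(j-a)\geq j+m$. By Taylor's formula $x_{y+\delta}$ is the required member.
\end{proof}

\subsection{Local lifts over orders}
Let $G=GL_N$ and let $v$ be a finite prime. Put $d_v=N^2-1$ if $v\nmid\ell$, and $d_v=(N^2-1)(1+[F_v:\Q_\ell])$ if $v|\ell$. We need the following results, valid for every residual representation of $G_v$.
\begin{itemize}
\item If $v|\ell$, the universal lifting ring over $\cO$ with a fixed determinant is reduced and flat of relative dimension $d_v$ (\cite[Corollary 5.4 and Theorem 5.6]{BIP1}).
\item If $v\nmid\ell$, the unrestricted universal lifting ring over $\cO$ is reduced and flat of relative dimension $N^2$ (\cite[Theorem 2.5]{shotton}).
\end{itemize}

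\begin{proposition}\label{local lifts}
Let $B_0\longrightarrow A$ be a surjection from an order to a finite local ring. Let $\rho_A:G_v\longrightarrow GL_N(A)$ be a representation and let $\chi:G_v\longrightarrow B_0^\times$ lift its determinant.
\begin{enumerate}
\item[(a)] The universal lifting ring $C$ over $B_0$ with determinant $\chi$ is flat over $B_0$. For each point $B_0\longrightarrow\cO$, the ring $C\otimes_{B_0}\cO$ is reduced.
\item[(b)] There are an order $B_1$, a factorisation $B_0\to B_1\to A$, and a lift of $\rho_A$ to $B_1$ with determinant $\chi$, each of whose specialisations has a chart of dimension $d_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $v\nmid\ell$. Twisting lifts of fixed determinant by unramified characters gives a morphism to the space of all lifts, which is finite, and is \'etale in characteristic zero. So the ring with fixed determinant has reduced generic fibre, and special fibre of dimension at most $d_v$. The same is true for $v|\ell$, by the result just quoted.

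By obstruction theory and the local Euler characteristic formula, $C$ is a quotient of $B_0[[x_1,\ldots,x_a]]$ by $a-d_v$ relations. Since $\dim C/\m_{B_0}C\leq d_v$, these relations form a regular sequence modulo $\m_{B_0}$. Hence $C$ is flat over $B_0$, with equidimensional fibres of dimension $d_v$. Part (a) follows.

By (a), $C$ embeds in the product of the rings $C\otimes_{B_0}\cO$. Each of these is reduced and flat over $\cO$, so no non-zero element vanishes at all the smooth points of its generic fibre. Part (b) now follows from Lemma \ref{compact} and Example \ref{examples}.
\end{proof}

\subsection{Deformations at auxiliary primes}\label{special section}
We return to a general $G$. Let $w\nmid\ell$ be a finite prime and let $B$ be an order or the ring $\cO$.

\begin{definition}
A tamely ramified representation $x:G_w\longrightarrow G(B)$ is \emph{special} if, after conjugation and for some choice of $\sigma_w$ and $\tau_w$,
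\[
x(\sigma_w)=s\in T(B),\qquad x(\tau_w)=u_\alpha(b),\qquad\alpha(s)=q_w,
\]
where $\alpha\in\Phi$, $b\in B$, and $s$ is regular. Here \emph{regular} means that for some $c$ we have $\ell^c\in(\beta(s)-1)B$ for all $\beta\in\Phi$. We then say that $s$ is $c$-regular and that $x$ is $c$-special.
\end{definition}

\begin{lemma}\label{torus}
Let $I$ be a proper open ideal of $B$ and let $\alpha\in\Phi$. Let $q\in\Z_\ell^\times$ and $e\in(G/G')(B)$ be congruent to $1$ modulo $I$. Then there is an $s\in T(B)$, congruent to $1$ modulo $I$, with $\alpha(s)=q$ and $\nu(s)=e$. If $q\neq1$ we can take $s$ to be regular.
\end{lemma}

\begin{proof}
Lift $e$ along the smooth map $T\longrightarrow G/G'$, and correct the value of $\alpha$ by an element of $T'(I)$. For the last statement, let $\lambda$ be a cocharacter of $T'$ orthogonal to $\pm\alpha$ and to no other root. Multiply $s$ by $\lambda(a)$, where $a\in\Z_\ell^\times$ is close to $1$ and avoids a finite set.
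\end{proof}

By the first statement, a small change of $(q,e)$ can be matched by a small change of $s$. A small enough change preserves $c$-regularity. We shall use this without comment when we approximate elements of $G_F$ by Frobenius elements.

Let $\lambda_\alpha:\g\longrightarrow W$ be the linear form which is zero on the root spaces and equals $d\alpha$ on the Lie algebra of $T'$. It is surjective, since $\lambda_\alpha(H_\alpha)=2$.

\begin{lemma}\label{special chart}
A $c$-special representation over $\cO$ has a chart of dimension $\dim\g$ whose depth is at most the valuation of $\ell^c$. If $b=0$, the tangent lattice consists of the tame cocycles $z$ with $z(\tau_w)\in\cO X_\alpha$ and $\lambda_\alpha(z(\sigma_w))=0$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be a basis for the cocharacters of $T'$ orthogonal to $\alpha$, and put $g=\prod_{\beta\in\Phi}u_\beta(y_\beta)$. Consider the family
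\[
\sigma_w\longmapsto g\,s\prod_i\lambda_i(1+y_i)\,g^{-1},\qquad\tau_w\longmapsto g\,u_\alpha(b+y_0)\,g^{-1}.
\]
The derivative $c_\beta$ is the coboundary of $-X_\beta$, with value $(1-\beta(s))X_\beta$ on $\sigma_w$. The values $c_i(\sigma_w)$ form a basis of $\ker d\alpha$, and $c_i(\tau_w)=0$. Finally $c_0(\sigma_w)=0$ and $c_0(\tau_w)=X_\alpha$. These cocycles are independent, and the coboundary of an element of the Lie algebra of $T'$ is a multiple of $c_0$. If a linear combination is integral, then evaluating on $\sigma_w$ and then on $\tau_w$ shows that its coefficients lie in $\ell^{-c}\cO$. The last statement is read off from the same values.
\end{proof}

\section{Constructing global lifts}

The construction has three stages. We first deform $\rho_A$ over truncated polynomial rings so as to make its image large. We then lift to an order, allowing infinitely many special primes. Finally we approximate the result by a finitely ramified representation.

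\subsection{The split problem}
Let $A$ be a finite local ring killed by $\ell^f$, and let $\rho_A:G_{F,S}\longrightarrow G(A)$ be a representation. Put $A_{r,n}=A[y_1,\ldots,y_r]/\y^n$, where $\y=(y_1,\ldots,y_r)$. We call $\rho:G_F\longrightarrow G(A_{r,n})$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\rho\equiv\rho_A\pmod\y$, and $\rho$ has the same multiplier as $\rho_A$;
\item[(A2)] $\rho(G_{F_S})=G'(\y)$;
\item[(A3)] $\rho|_{G_v}$ is conjugate to $\rho_A|_{G_v}$ for $v\in S$;
\item[(A4)] if $\rho$ is ramified at $w\notin S$, then $q_w\equiv1\pmod{\ell^f}$, and for a suitable choice of generators $\rho(\sigma_w)=1$ and $\rho(\tau_w)$ is conjugate to an element of some $u_\alpha(\y)$.
\end{enumerate}

\begin{proposition}\label{split}
Admissible representations exist for all $r,n\geq1$.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $r$ at once. For $n=1$ take $\rho_A$. Assume the result for $n$, and put $M_r=\g\otimes\y^n/\y^{n+1}$. The action of $G_F$ on $M_r$ depends only on $\rho_A$. Let $K_0$ be the field cut out by $\rho_A$ over $F(\mu_{\ell^f})$.

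Let $\rho$ be admissible over $A_{r,n}$. At every prime $v$ it has a lift $x_v$ to $A_{r,n+1}$ of the same shape: unramified, or as in (A3) or (A4). Suppose for the moment that $\rho$ has some global lift $\rho'$ with the right multiplier. Choose $\Sigma\supseteq S$ outside which $\rho'$ is unramified, and write $x_v=(1+z_v)\rho'$ for $v\in\Sigma$. Let $K$ be the field cut out by $\rho'$ over $K_0$. If $(z_v)$ satisfies conditions (i) and (ii) of Proposition \ref{doubling}, we apply that proposition with all $\gamma_i=1$ and with generators $\Ad(g)X_\alpha\otimes b$ of $M_r$, which exist by (G1). The representation $(1+h)\rho'$ is then admissible. Here (A2) follows from (G2) when $n\geq2$, and when $n=1$ it holds because every generator occurs as a value on inertia.

When $n=1$ we take $\rho'=\rho_A$ and $z_v=0$, and we are done. For $n\geq2$ we arrange the two suppositions by specialisation. Label $rm$ variables as $y_{i,j}$, and for $a\in\{0,1\}^m$ let $\phi_a$ be the $A$-algebra map given by $y_{i,j}\mapsto a_jy_i$. If $a\neq0$ then $\phi_a$ is surjective and preserves admissibility. For each $b\in A_{rm,n+1}$ the function $a\mapsto\phi_a(b)$ has degree at most $n$. Also $\phi_0$ kills $M_{rm}$.

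First take $\rho$ admissible over $A_{rm,n}$, and let $o\in\Sha^2(F,M_{rm})$ be its obstruction (O1). The function $a\mapsto\phi_a(o)$ has degree at most $n$, and it takes values in the finite group $\Sha^2(F,M_r)$, which does not depend on $m$. By Lemma \ref{polynomial}(b) it vanishes at some $a\neq0$ if $m$ is large. So for every $r$ there is an admissible representation over $A_{r,n}$ which has a global lift.

Now take such a representation in $rm$ variables, with $\rho'$, $\Sigma$ and $(z_v)$ as above. Put
\[
\mathcal G:=G'(\y A_{r,n+1})\rtimes\Gal(K_0/F).
\]
Then $g\mapsto(\phi_a\rho'(g)\rho_A(g)^{-1},\,g|_{K_0})$ is a homomorphism $\pi_a:G_F\longrightarrow\mathcal G$. For $a\neq0$ it is surjective, by (A2) and (G2). Conditions (i) and (ii) for $\phi_a\rho'$ therefore say that
\begin{equation}\label{conditions}
\sum_{v\in\Sigma}\langle\phi_az_v,\eta\circ\pi_a\rangle_v=0,\qquad\sum_{v\in\Sigma}\langle\phi_az_v,\theta\phi_az_v\rangle_v=0
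\end{equation}
for all $\eta\in Z^1(\mathcal G,M_r^*)$ and $\theta\in\Hom_{G_F}(M_r,M_r^*)$. The number of these equations does not depend on $m$, and they hold at $a=0$.

Embed $G$ in a general linear group. Each pairing in \eqref{conditions} is the invariant of a $2$-cocycle. The value of this cocycle at a fixed pair $(g,g')$ is a function of $\phi_az_v(g)$, $\phi_az_v(g')$ and the matrix entries of $\phi_a\rho'(g')$. These lie in finite $\ell$-groups independent of $m$, and they have degree at most $n$ in $a$. By Lemma \ref{polynomial}(a) the cocycle has degree bounded independently of $m$. The invariant map is additive, so the same is true of the sums in \eqref{conditions}. For large $m$, Lemma \ref{polynomial}(b) gives a solution $a\neq0$, and this completes the induction.
\end{proof}

\subsection{Lifts with infinitely many special primes}
Let $\kappa$ be as in Theorem \ref{annihilation}, and put $n_0:=4\kappa+1$. Let $B$ be an order, let $t\in\m_B$ be a non-zero-divisor, and let $\chi:G_{F,S}\longrightarrow(G/G')(B)$ be a homomorphism. All representations in this subsection have multiplier $\chi$.

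\begin{proposition}\label{infinite}
Let $\rho_{n_0}:G_F\longrightarrow G(B/t^{n_0})$ be a representation such that \textup{(R)} holds and $\rho_{n_0}(G_{F_S})=G'(tB/t^{n_0}B)$. Suppose that $\rho_{n_0}$ has a lift $x_v$ to $B$ at each $v\in S$, and a special lift to $B$ at every other prime where it is ramified. Then there are a representation $\rho:G_F\longrightarrow G(B)$ and a constant $c$ such that:
\begin{itemize}
\item $\rho\equiv\rho_{n_0}\pmod{t^2}$;
\item $\rho|_{G_v}$ is conjugate to $x_v$ for $v\in S$; and,
\item $\rho$ is unramified or $c$-special at every other prime.
\end{itemize}
\end{proposition}

\begin{proof}
Put $m=2\kappa+1$ and $M=\g\otimes B/t^m$, and choose $f$ with $\ell^f\in t^{n_0}B$. By (G2), any representation congruent to $\rho_{n_0}$ modulo $t^2$ maps $G_{F_S}$ onto the whole congruence subgroup of level $t$. So Theorem \ref{annihilation} applies to it, for any finite Galois $F'\subseteq F_S$ containing $\mu_{\ell^f}$.

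Choose $\gamma_0\in\ker\rho_{n_0}$ with $\omega(\gamma_0)\equiv1\pmod{\ell^f}$ and $\omega(\gamma_0)\neq1$. For each root $\alpha$, Lemma \ref{torus} gives a regular $s_\alpha\in T(B)$, congruent to $1$ modulo $t^{n_0}$, with $\alpha(s_\alpha)=\omega(\gamma_0)$ and $\nu(s_\alpha)=\chi(\gamma_0)$. Choose $c$ so that every $s_\alpha$ is $c$-regular and the given special lifts are $c$-special. By (G1) the group $M$ has generators $X_i=b_i\Ad(g_i)X_{\alpha_i}$.

We construct representations $\rho_n$ over $B/t^n$ for $n\geq n_0$. Each is unramified outside a finite set $\Sigma_n\supseteq S$, and comes with local lifts $x_{v,n}$ over $B$ for $v\in\Sigma_n$. These are conjugate to $x_v$ if $v\in S$, and are unramified or $c$-special otherwise. Suppose that $\rho_n$ has been found.

The obstruction (O1) to lifting $\rho_n$ modulo $t^{n+m}$ lies in $\Sha^2(F,M)$. This group is killed by $t^\kappa$, by duality and Theorem \ref{annihilation}(a). By \eqref{shift} there is a representation $\rho'$ modulo $t^{n-\kappa+m}$ which agrees with $\rho_n$ modulo $t^{n-\kappa}$. Enlarge $\Sigma_n$ to contain the primes where $\rho'$ is ramified, choosing unramified lifts $x_{v,n}$ of $\rho_n$ at the added primes. Write
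\[
x_{v,n}\equiv(1+t^{n-\kappa}z_v)\rho'\pmod{t^{n-\kappa+m}},\qquad z_v\in Z^1(G_v,M).
\]

Let $F'\subseteq F_S$ be cut out by $\omega$ and $\chi$ modulo a high power of $\ell$, and let $K$ be cut out by $\rho'$ over $F'$. By Theorem \ref{annihilation} the classes $t^\kappa z_v$ satisfy conditions (i) and (ii) of Proposition \ref{doubling}. The elements $\rho'(\gamma_0)$ and $g_is_{\alpha_i}g_i^{-1}$ differ by an element of $G'(tB)$. So there are $\gamma_i\in G_{F_S}\gamma_0$ with $\rho'(\gamma_i)=g_is_{\alpha_i}g_i^{-1}$, and these act trivially on $M$ and $\mu_{\ell^f}$. Let $h$ and $Q$ be given by Proposition \ref{doubling} for these data. Put $\Sigma_{n+1}=\Sigma_n\cup Q$ and
\[
\rho_{n+1}:=(1+t^{n-2\kappa}h)\rho'\pmod{t^{n+1}}.
\]
This is a representation, since $n-2\kappa\geq m$ and $n-2\kappa+m=n+1$.

At $v\in\Sigma_n$, the representation $\rho_{n+1}$ is the reduction of a conjugate $x_{v,n+1}$ of $x_{v,n}$ by an element of $G'(t^{n-2\kappa}B)$. At $w\in Q$ we have, for some $i$,
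\[
\rho_{n+1}(\sigma_w)=g_is_{\alpha_i}g_i^{-1},\qquad\rho_{n+1}(\tau_w)=g_iu_{\alpha_i}(\pm t^{n-2\kappa}b_i)g_i^{-1}.
\]
By the choice of $F'$, the pair $(q_w,\chi(\sigma_w))$ is as close as we please to $(\omega(\gamma_0),\chi(\gamma_0))$. A small change of $s_{\alpha_i}$ therefore gives a $c$-special lift $x_{w,n+1}$. This completes the inductive step.

Since $\rho_{n+1}\equiv\rho_n\pmod{t^{n-2\kappa}}$, the $\rho_n$ converge to a representation $\rho$. The conjugating elements converge at each prime, and so $\rho$ has the stated local behaviour.
\end{proof}

\subsection{Finitely ramified approximations}
Let $\cO$, $E$ and $\varpi$ be as in section 4.

\begin{proposition}\label{finite}
Let $\rho:G_F\longrightarrow G(\cO)$ be a representation whose multiplier $\chi$ is unramified outside $S$. Assume that:
\begin{itemize}
\item $\rho(G_{F_S})$ is open in $G'(\cO)$;
\item for some $c$, $\rho$ is unramified or $c$-special at each prime outside $S$;
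\item for $v\in S$ we are given a chart of dimension $d_v$ at $\rho|_{G_v}$, and
\begin{equation}\label{inequality}
\delta:=\sum_{v\in S}(d_v-\dim\g)\geq0.
\end{equation}
\end{itemize}
Then $\rho$ is congruent, modulo any given power of $\varpi$, to a finitely ramified representation $G_F\longrightarrow G(\cO)$ with multiplier $\chi$ whose restriction at each $v\in S$ is a member of the given chart.
\end{proposition}

\begin{proof}
We first fix some constants. Put $M_r=\g\otimes\cO/\varpi^r$, and identify $M_r^*$ with $\Hom_\cO(M_r,\cO/\varpi^r)(1)$. Let $K$ be the field cut out by $\rho$ over $F_S$. The normal subgroup $P=\Gal(K/F_S)$ of $\Gal(K/F)$ is open in $G'(\cO)$, so it acts absolutely irreducibly on $\g\otimes E$ and on its dual. By Lazard's results \cite{lazard} and Whitehead's lemma, the cohomology groups of $P$ with coefficients in $\g\otimes\cO$ or its dual are finitely generated, and are finite in degree one. Together with Burnside's theorem, this gives a constant $e$ such that, for every $r$ and for $V=M_r$ or $M_r^*$:
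\begin{enumerate}
\item[(a)] $\len H^0(F,V)\leq e$, and $\varpi^eH^1(K/F,V)=0$;
\item[(b)] a $P$-stable submodule of $V$ not contained in $\varpi^{j+1}V$ contains $\varpi^{j+e}V$.
\end{enumerate}
Put $m=12e+1$, and fix a root $\alpha$. As in the proof of Proposition \ref{infinite}, Lemma \ref{torus} gives a $\gamma\in G_F$ such that $\rho(\gamma)$ is a regular element of $T(\cO)$ with $\alpha(\rho(\gamma))=\omega(\gamma)$. Increase $c$ so that $\rho(\gamma)$ is $c$-regular. Let $a$ bound the depths of the given charts and of the charts of Lemma \ref{special chart}. Take any $n\geq2a+2m$, and put $\rho_n=\rho\bmod\varpi^n$.

Consider finite sets $\Sigma\supseteq S$ outside which $\rho_n$ is unramified, together with a $c$-special lift of $\rho_n|_{G_w}$ for each $w\in\Sigma-S$. Such sets exist by hypothesis. Every $v\in\Sigma$ then has a chart, with tangent lattice $Z_v$. For $r\leq m$ let $L_v(r)$ be the image of $Z_v$ in $H^1(G_v,M_r)$. These groups define Selmer and dual Selmer groups $\Sel(r)$ and $\Sel^*(r)$. Choose $\Sigma$ and the lifts so that $\len\Sel(m)$ is as small as possible.

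\medskip\noindent
{\it Claim:} $\varpi^{m-1}\Sel^*(m)=0$.

\medskip\noindent
{\it Proof of claim:} Suppose that $\psi\in\Sel^*(m)$ has $\varpi^{m-1}\psi\neq0$. We first find a Selmer class of large order. Since $Z_v$ is saturated, $Z_v/\varpi^r$ embeds in $Z^1(G_v,M_r)$, and its image contains the coboundaries. Hence
\[
\len L_v(r)-\len H^0(G_v,M_r)=r(\operatorname{rank}Z_v-\dim\g).
\]
By \eqref{wiles} and (a), $\len\Sel(r)-\len\Sel^*(r)$ differs from $r\delta$ by at most $e$.

By (a), the map $H^1(G_{F,\Sigma},M_r)\longrightarrow H^1(G_{F,\Sigma},M_m)[\varpi^r]$ has kernel and cokernel of length at most $e$. The inverse image of $\Sel(m)$ is $\Sel(r)$, again by saturation. The same statements hold for the dual groups, because $L_v(m)$ maps onto $L_v(r)$. Thus $\len\Sel(r)$ differs from $\len\Sel(m)[\varpi^r]$ by at most $e$, and likewise for $\Sel^*$. As $\delta\geq0$, we obtain
\[
\len\varpi^r\Sel(m)\geq\len\varpi^r\Sel^*(m)-4e.
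\]
Taking $r=m-4e-1$, we find $\phi\in\Sel(m)$ with $\varpi^{m-4e-1}\phi\neq0$.

Choose cocycles for $\phi$ and $\psi$. By (a), neither is killed by $\varpi^{m-5e-1}$ on $G_K$. By (b), the values of each on $G_K$ span a submodule containing $\varpi^{6e}V$. So the two homomorphisms
\[
x\longmapsto\lambda_\alpha(\phi(x)),\qquad x\longmapsto X_\alpha\cdot\psi(x)
\]
on $G_K$ are non-zero modulo $\varpi^{6e+1}$. Their kernels modulo $\varpi^{6e+1}$ have index at least $\ell\geq3$, and two cosets of such subgroups cannot cover $G_K$. Hence there is an $x\in G_K$ such that $\lambda_\alpha(\phi(x\gamma))$ and $X_\alpha\cdot\psi(x\gamma)$ both have valuation at most $6e$.

Choose a prime $w\notin\Sigma$ such that $\sigma_w$ agrees with $x\gamma$ under $\rho_n$, $\phi$ and $\psi$, and is close to it under $\omega$ and $\chi$. Then $\rho_n|_{G_w}$ has a $c$-special lift with $b=0$. Add $w$ to $\Sigma$, and let $\Sel^+$ be the Selmer group in which the condition at $w$ is $H^1_{\mathrm{nr}}+L_w(m)$. This condition contains $H^1_{\mathrm{nr}}$ with colength $m$. By Lemma \ref{special chart} and local duality, its dual Selmer group is the kernel of $\eta\mapsto X_\alpha\cdot\eta(\sigma_w)$ on $\Sel^*(m)$. Because of $\psi$, this kernel has colength at least $m-6e$. So \eqref{wiles} gives
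\[
\len\Sel^+\leq\len\Sel(m)+6e.
\]
The Selmer group for $\Sigma\cup\{w\}$ is the kernel of $z\mapsto\lambda_\alpha(z(\sigma_w))$ on $\Sel^+$. Because of $\phi$, it has colength at least $m-6e>6e$. This contradicts minimality, and proves the claim.

\medskip
We now keep $\Sigma$ fixed. Let $U_v$ be the set of members of the chart at $v$ given by Lemma \ref{moving}. Suppose that for some $i\geq n$ we have $\rho_i:G_{F,\Sigma}\longrightarrow G(\cO/\varpi^i)$, congruent to $\rho$ modulo $\varpi^m$, whose restriction at each $v\in\Sigma$ lifts to some $x_v\in U_v$. This holds for $i=n$.

Put $j=i+1-m$. By \eqref{shift}, the obstruction (O2) to lifting $\rho_i\bmod\varpi^j$ to $\cO/\varpi^{i+1}$, with local lifts $x_v$, is a multiple of $\varpi^{m-1}$. By the claim it vanishes on $\Sel^*(m)$. It can therefore be cancelled by local classes in the groups $L_v(m)$. So there is a representation $\rho_{i+1}$ of $G_{F,\Sigma}$, congruent to $\rho_i$ modulo $\varpi^j$, with
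\[
\rho_{i+1}|_{G_v}\equiv(1+\varpi^jz_v)x_v\pmod{\varpi^{i+1}},\qquad z_v\in Z_v.
\]
(Conjugations have been absorbed into $z_v$.) Since $j\geq2a+m$, Lemma \ref{moving} shows that $\rho_{i+1}|_{G_v}$ again lifts to $U_v$.

The $\rho_i$ converge to a representation of $G_{F,\Sigma}$ congruent to $\rho$ modulo $\varpi^{n+1-m}$. Its restrictions lie in the compact sets $U_v$. As $m$ does not depend on $n$, the proposition follows.
\end{proof}

\section{Lifting to characteristic zero}

\subsection{Proof of the main theorem}
We first prove a local-global principle for the groups $G$ of section \ref{groups}.

\begin{theorem}\label{general}
Assume that $\zeta_\ell\notin F$. Let $B_0\longrightarrow A$ be a surjection from an order to a finite local ring. Let $\rho_A:G_{F,S}\longrightarrow G(A)$ be a representation, and let $\chi:G_{F,S}\longrightarrow(G/G')(B_0)$ lift its multiplier. For each $v\in S$, suppose we are given a local condition $\cC_v$ and a lift $x_v:G_v\longrightarrow G(B_0)$ with multiplier $\chi$, all of whose specialisations are smooth points of $\cC_v$ of dimension $d_v$. Assume the inequality \eqref{inequality}.

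Then there are an order $B$, a factorisation $B_0\to B\to A$, and a finitely ramified lift $\rho:G_F\longrightarrow G(B)$ of $\rho_A$ with multiplier $\chi$ such that:
\begin{itemize}
\item the image of $\rho$ contains an open subgroup of $G'(B)$; and,
\item for $v\in S$, every specialisation of $\rho|_{G_v}$ lies in $\cC_v$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\cO'$ be the ring of integers of a finite Galois extension of $W[1/\ell]$. If $B'$ solves the problem for $B_0\otimes_W\cO'\longrightarrow A\otimes_W\cO'$, then the inverse image of $A$ in $B'$ is an order which solves the original problem. We may therefore assume that (R) holds, and that the chart at each specialisation of $x_v$ is defined over the corresponding factor of the normalisation of $B_0$.

Let $B$ and $t$ be given by Lemma \ref{blowup} with $n=n_0$. Then $B/t^{n_0}$ is an $A$-algebra, and the composite $A\to B/t^{n_0}\to A$ is the identity. Modulo $t^{n_0}$, both $\chi$ and the $x_v$ are obtained from $\rho_A$ by extension of scalars.

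Let $b_1,\ldots,b_r$ generate the $W$-module $B$. Take an admissible representation over $A_{r,n_0}$, as in Proposition \ref{split}, and let $\rho_{n_0}$ be its image under $y_i\mapsto tb_i$. By (A2) and (G2) we have $\rho_{n_0}(G_{F_S})=G'(tB/t^{n_0}B)$. By (A3), a conjugate of $x_v$ lifts $\rho_{n_0}|_{G_v}$ for $v\in S$. By (A4) and Lemma \ref{torus}, $\rho_{n_0}$ has a special lift at every other prime where it is ramified. Proposition \ref{infinite} now gives a representation $\rho_\infty:G_F\longrightarrow G(B)$, and $\rho_\infty(G_{F_S})=G'(tB)$ by (G2).

Let $\widetilde B=\prod\cO_i$ be the normalisation of $B$, and choose $n$ with $\ell^n\widetilde B\subseteq t^2B$. Proposition \ref{finite} applies to $\rho_\infty$ over each $\cO_i$. We obtain a finitely ramified $\rho:G_F\longrightarrow G(\widetilde B)$ with multiplier $\chi$, satisfying the local conditions, and congruent to $\rho_\infty$ modulo $\ell^n\widetilde B$. This congruence forces $\rho$ to take values in $G(B)$ and to agree with $\rho_{n_0}$ modulo $t^2$. Hence $\rho$ lifts $\rho_A$, and its image contains $G'(tB)$.
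\end{proof}

\begin{proof}[Proof of the main theorem]
The group algebra $B_0=W[1+\m_A]$ is an order which maps onto $A$. If a determinant $\chi$ is given, we use it. Otherwise we lift $\det\rho_A$ by the evident homomorphism $A^\times=k^\times\times(1+\m_A)\longrightarrow B_0^\times$. Choose $S$ outside which $\rho_A$ and $\chi$ are unramified, and impose no local conditions.

Apply Proposition \ref{local lifts} at the finite primes of $S$ in turn, enlarging $B_0$ each time, and use Example \ref{examples}(b) at the infinite primes. This gives local lifts $x_v$ as in Theorem \ref{general}, with
\[
\sum_{v\in S}(d_v-\dim\g)=[F:\Q](N^2-1)-\sum_{v|\infty}\dim\g^{G_v}\geq0.
\]
The existence of $B$ and $\rho$ follows.

Finally, a non-zero element of the profinite ring $R$ has non-zero image in some finite quotient $A$. By what we have just shown, $R\longrightarrow A$ factors through a finitely ramified lift over an order $B$. As $B$ embeds in a product of copies of $\Zb$, the element is non-zero at one of the specialisations of this lift. So $R$ embeds in a product of copies of $\Zb$, and is reduced and flat.
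\end{proof}

\subsection{Geometric lifts}
Now let $F$ be totally real. A representation into $G$ is \emph{odd} if every complex conjugation fixes a subspace of $\g\otimes k$ of dimension $|\Phi|/2$. We call a representation of $G_v$, $v|\ell$, over an order \emph{regular de Rham} if all its specialisations are de Rham with regular Hodge--Tate cocharacters.

We use the following result of Bellovin and Gee \cite[\S3.3]{BG}. Fix a multiplier and an inertial type, and also a regular Hodge type if $v|\ell$. Then the corresponding reduced flat quotient of the local lifting ring has generically smooth generic fibre, equidimensional of dimension $\dim\g$ if $v\nmid\ell$, and of dimension $\dim\g+[F_v:\Q_\ell]\,|\Phi|/2$ if $v|\ell$.

\begin{theorem}\label{geometric}
Let $F$ be totally real and let $\ell$ be odd. Let $\rho_A:G_{F,S}\longrightarrow G(A)$ be an odd representation over a finite local ring, and let $\chi:G_{F,S}\longrightarrow(G/G')(W)$ lift its multiplier. The following are equivalent.
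\begin{enumerate}
\item[(a)] For each finite $v\in S$, the restriction $\rho_A|_{G_v}$ has a lift with multiplier $\chi$ to some order, which is regular de Rham if $v|\ell$.
\item[(b)] $\rho_A$ has a finitely ramified lift with multiplier $\chi$ to some order $B$, which is regular de Rham at all $v|\ell$ and whose image contains an open subgroup of $G'(B)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (b) implies (a). Assume (a). Let $\cC_v$ consist of the regular de Rham representations if $v|\ell$, and of all representations otherwise. For finite $v\in S$, each specialisation of the given local lift lies on one of the rings just described. An element of the universal lifting ring which vanishes at all the smooth points of these rings therefore vanishes on the given lift, and so maps to zero in $A$. By Lemma \ref{compact} and Example \ref{examples}, $\rho_A|_{G_v}$ has a lift to an order $B_v$ whose specialisations are smooth points of $\cC_v$ of the stated dimension.

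Let $B_0$ be the tensor product over $W$ of $W[1+\m_A]$ and the $B_v$. As $\rho_A$ is odd, the primes above $\ell$ contribute $[F:\Q]\,|\Phi|/2$ to \eqref{inequality} and the infinite primes contribute $-[F:\Q]\,|\Phi|/2$. So Theorem \ref{general} applies.
\end{proof}

\subsection{A modularity result when $N=2$ and $F=\Q$}
For $N_0$ prime to $\ell$, let $\mathbb T(N_0)$ be the $\ell$-adic Hecke algebra of tame level $N_0$. This is the inverse limit over $j$ of the $\Z_\ell$-algebras generated by the operators $T_p$, $p\nmid N_0\ell$, on the sum of the spaces of modular forms on $\Gamma_1(N_0)$ of weight at most $j$.

\begin{theorem}\label{modular}
Let $A$ be a finite local ring of residue characteristic $\ell\geq5$. Let $\rho_A:G_\Q\longrightarrow GL_2(A)$ be a representation in which complex conjugation has determinant $-1$. Then for some $N_0$ there is a continuous homomorphism $\mathbb T(N_0)\longrightarrow A$ sending $T_p$ to $\operatorname{tr}\rho_A(\Frob_p)$ for all $p\nmid N_0\ell$.
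\end{theorem}

\begin{proof}
Write $\det\rho_A=\omega^a\psi_0\psi_1$, where $\psi_0$ has Teichm\"uller values and is unramified at $\ell$, and $\psi_1$ has values in $1+\m_A$. Lifting $\psi_1$ tautologically gives a character $\chi$ over $B_0=W[1+\m_A]$. At $\ell$, each specialisation of $\chi$ is a crystalline character times the square of a character of finite order.

When the determinant is fixed and crystalline, the crystalline points with distinct Hodge--Tate weights are Zariski dense in the local lifting space (\cite[Theorem 1.2]{BIP2}). Twist, and use Proposition \ref{local lifts}(a). We find that no non-zero element of the lifting ring over $B_0$ at $\ell$ vanishes at all its regular de Rham points. As in the proof of Theorem \ref{geometric}, after enlarging $B_0$ we get a local lift whose specialisations are smooth points of dimension $4$ of the regular de Rham condition. At the other primes we use Proposition \ref{local lifts} and Example \ref{examples}(b). The sum in \eqref{inequality} is $1-1=0$.

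Theorem \ref{general} now gives a lift $\rho:G_\Q\longrightarrow GL_2(B)$. Its specialisations are absolutely irreducible, odd, finitely ramified, and de Rham at $\ell$ with distinct Hodge--Tate weights. For $\ell\geq5$ the Fontaine--Mazur conjecture is known for such representations, the last cases being due to Pan \cite{pan}. So each specialisation is a twist by a power of $\omega$ of the representation attached to a cuspidal eigenform. Choose $N_0$ so that the levels of these finitely many forms divide $N_0\ell^r$ for some $r$.

Eigenforms of level $N_0\ell^r$, and their twists by powers of $\omega$, are $\ell$-adic eigenforms of tame level $N_0$. They therefore define continuous homomorphisms $\mathbb T(N_0)\longrightarrow\Zb$ (see \cite[Chapter III]{gouvea}). Taken together, these send $T_p$ to $\operatorname{tr}\rho(\Frob_p)$, which lies in the closed subring $B$ of $\prod\Zb$. Hence they map $\mathbb T(N_0)$ into $B$, and we compose with $B\longrightarrow A$.
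\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} E. Aichinger and J. Moosbauer, \emph{Chevalley--Warning type results on abelian groups}, J. Algebra \textbf{569} (2021), 30--66.

\bibitem{BG} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019), 333--378.

\bibitem{boeckle} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. \textbf{123} (2001), 985--1007.

\bibitem{BIP1} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\=unas, \emph{On local Galois deformation rings}, Forum Math. Pi \textbf{11} (2023), e30.

\bibitem{BIP2} G. B\"ockle, A. Iyengar and V. Pa\v{s}k\=unas, \emph{Zariski density of crystalline points}, Proc. Natl. Acad. Sci. USA \textbf{120} (2023); arXiv:2206.06944.

\bibitem{deo} S. V. Deo, \emph{On density of modular points in pseudo-deformation rings}, arXiv:2105.05823.

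\bibitem{FKP1} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. \textbf{170} (2021), 3505--3599.

\bibitem{FKP2} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. \textbf{228} (2022), 415--492.

\bibitem{gouvea} F. Q. Gouv\^ea, \emph{Arithmetic of $p$-adic modular forms}, Lecture Notes in Math., vol. 1304, Springer, 1988.

\bibitem{GM} F. Q. Gouv\^ea and B. Mazur, \emph{On the density of modular representations}, Computational perspectives on number theory, Amer. Math. Soc., 1998, pp. 127--142.

\bibitem{HR} S. Hamblen and R. Ramakrishna, \emph{Deformations of certain reducible Galois representations, II}, Amer. J. Math. \textbf{130} (2008), 913--944.

\bibitem{KLR} C. Khare, M. Larsen and R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. \textbf{127} (2005), 709--734.

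\bibitem{lazard} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem{luo} Y. Luo, \emph{Lifting mod $p$ Galois representations over global fields}, arXiv:2612.44356.

\bibitem{man} J. Manoharmayum, \emph{Lifting $N$-dimensional Galois representations to characteristic zero}, arXiv preprint, 2013.

\bibitem{mazur} B. Mazur, \emph{Deforming Galois representations}, Galois groups over $\Q$, Springer, 1989, pp. 385--437.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second ed., Springer, 2008.

\bibitem{NP} S. Nikoloski and S. Patrikis, \emph{Lifting mod $p^n$ Galois representations}, arXiv:2610.23579.

\bibitem{pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022), 1031--1169.

\bibitem{ramakrishna} R. Ramakrishna, \emph{Lifting Galois representations}, Invent. Math. \textbf{138} (1999), 537--562.

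\bibitem{scavia} F. Scavia, \emph{The lifting problem for Galois representations of global fields}, arXiv:2611.17255.

\bibitem{shotton} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. \textbf{167} (2018), 603--678.

\end{thebibliography}

\end{document}
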